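# The cuspidal and residual spectra of symplectic and odd orthogonal groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine which representations in the discrete automorphic spectrum of $\mathrm{Sp}_{2n}$ and split $\mathrm{SO}_{2n+1}$ are cuspidal. The criterion has a global part, on central Rankin–Selberg values, and a local part, on intertwining operators. We construct the whole residual spectrum from simple poles of maximal parabolic Eisenstein series, and we find all poles in $\operatorname{Re}s>0$ of maximal parabolic cuspidal Eisenstein series. The number field and the archimedean components are arbitrary.

## 1. Introduction

Let $F$ be a number field. Let $G_n$ be $\mathrm{Sp}_{2n}$ or split $\mathrm{SO}_{2n+1}$, and put $(N,R)=(2n+1,\wedge^2)$ or $(2n,\mathrm{Sym}^2)$ accordingly. Cuspidal representations of $\mathrm{GL}_a(\mathbb A)$ are normalized to have central character trivial on $\mathbb R_{>0}$. We write $\nu=|\det|$, and $\times$, $\rtimes$ for normalized parabolic induction.

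Arthur [A13] decomposes the space of square-integrable automorphic forms on $G_n$ into near equivalence classes $\mathcal A_\psi$. They are indexed by *discrete parameters*, which are formal sums
$$\psi=\sum_i(\tau_i,b_i)$$
of distinct pairs. Here $\tau_i$ is a self-dual cuspidal representation of $\mathrm{GL}_{a_i}$, and $\sum a_ib_i=N$. The integer $b_i$ is even exactly when $L(s,\tau_i,R)$ has a pole at $1$, and $\prod\omega_{\tau_i}^{b_i}=1$. We set $(\tau,0)=0$.

This classification does not say which constituents of $\mathcal A_\psi$ are cuspidal. For $\mathrm{GL}_n$, the residual spectrum was determined by Mœglin and Waldspurger [MW89].

### Previous results

* For a cuspidal $\sigma$ and a quadratic character $\chi$, the largest pole of the Eisenstein series attached to $\chi\otimes\sigma$ is governed by theta lifts. See [GJS] for orthogonal groups, [JW] for symplectic groups and [W] for metaplectic groups. This bounds the summands $(\chi,b)$ of cuspidal parameters. Jiang and Liu [JL] found families of packets with no cuspidal member.
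* Residual representations were constructed in the unramified Borel case [M91, KO, H] and for certain other families of parameters [JLZ].
* The strongest general results are Mœglin's [M01, M08, M10, M11]. She posed the problem of characterizing the non-cuspidal representations, found condition (G) below, and developed the $p$-adic local theory. Her necessary and sufficient conditions in [M11] assume that $F$ is totally real, that the inducing representation is cohomological, and that the infinitesimal character is regular and integral. They also assume multiplicity one. These hypotheses exclude complex places, Maass forms, and every $\psi$ containing both $(\tau,b)$ and $(\tau,b-2)$.

### New results

Let $\pi=\otimes\pi_v\subset\mathcal A_\psi$ be irreducible, and let $\tau$ be a cuspidal representation of $\mathrm{GL}_a$. Let
$$M(s,\tau_v,\pi_v):\tau_v\nu^s\rtimes\pi_v\to\tau_v^\vee\nu^{-s}\rtimes\pi_v$$
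be the standard intertwining operator. Locally and globally, put
$$r(s,\tau,\psi)=\frac{L(2s,\tau,R)}{L(2s+1,\tau,R)}\prod_i\frac{L(s-\frac{b_i-1}2,\tau\times\tau_i)}{L(s+\frac{b_i+1}2,\tau\times\tau_i)},$$
and define $N_\psi(s,\tau_v,\pi_v)=r(s,\tau_v,\psi_v)^{-1}M(s,\tau_v,\pi_v)$.

For a summand $(\tau,b)$ of $\psi$ with $b\ge2$, put $x=(b-1)/2$. Consider two conditions.

**(G)** $L(\frac12,\tau\times\tau')\ne0$ for every summand of $\psi$ of the form $(\tau',b-1)$.

**(L)** $N_\psi(x,\tau_v,\pi_v)\neq0$ for every place $v$.

The operator in (L) is defined at $x$ by Theorem C. It is nonzero whenever $\pi_v$ is spherical, so (L) concerns finitely many places.

**Theorem A.** *An irreducible $\pi\subset\mathcal A_\psi$ is non-cuspidal if and only if some summand $(\tau,b)$ of $\psi$ with $b\ge2$ satisfies (G) and (L). In that case $\pi$ is orthogonal to all cusp forms. In particular, no representation occurs in both the cuspidal and the residual spectrum.*

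To construct the residual spectrum, put $\psi'=\psi-(\tau,b)+(\tau,b-2)$. We attach the following data to $(\tau,b)$.

* **Type I:** $(\tau,b-2)$ is not a summand of $\psi$. This includes $b=2$. Put $\psi^-=\psi'$, $S=\tau$, $s_1=x$ and $\mathcal V=\mathcal A_{\psi'}$.
* **Type II:** $(\tau,b-2)$ is a summand of $\psi$. Put $\psi^-=\psi-(\tau,b)-(\tau,b-2)$, $S=\mathrm{Speh}(\tau,b-1)$ and $s_1=\frac12$. Put $S'=\mathrm{Speh}(\tau,b-2)$. The global intertwining operator $M_{S'}(0)$ is a unitary involution of $S'\rtimes\mathcal A_{\psi^-}$. Let $\mathcal V$ be its fixed space.

**Theorem B.**

1. *The Eisenstein series $E(f,s)$, for $f\in S\rtimes\mathcal A_{\psi^-}$, have at most a simple pole at $s_1$. Their residues form a subrepresentation $\mathcal R_{\tau,b}\subset\mathcal A_\psi$.*
2. *The orthogonal complement of the cusp forms in $\mathcal A_\psi$ is $\sum_{(\tau,b)}\mathcal R_{\tau,b}$.*
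3. *If (G) fails, then $\mathcal R_{\tau,b}=0$. If (G) holds, then $\mathcal R_{\tau,b}$ is the sum of all irreducible $\pi\subset\mathcal A_\psi$ satisfying (L). In that case, for any decomposition $\mathcal V=\bigoplus\pi'$ into irreducibles,*
$$\mathcal R_{\tau,b}\cong\bigoplus_{\pi'}\ \bigotimes_v\operatorname{Im}N_{\psi'}(x,\tau_v,\pi'_v).\tag{1}$$

**Theorem C.** *For every place $v$, every cuspidal $\tau$ and every irreducible $\pi\subset\mathcal A_\psi$, the operator $N_\psi(s,\tau_v,\pi_v)$ is holomorphic at all real $s\ge\frac12$. If $\tau$ is self-dual, its image there is zero or irreducible.*

Mœglin proved this at finite places, and at real places under the hypotheses listed above. The general archimedean case is new.

**Corollary D.** *Let $\sigma\subset\mathcal A_\psi$ be irreducible and cuspidal, and let $\tau$ be cuspidal on $\mathrm{GL}_a$. The poles in $\operatorname{Re}s>0$ of the Eisenstein series attached to $\tau\otimes\sigma$ are exactly the points $x=(b-1)/2$ such that:*

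* *$\psi+(\tau,b)-(\tau,b-2)$ is a discrete parameter;*
* *$L(\frac12,\tau\times\tau')\ne0$ for every summand $(\tau',b-1)$ of $\psi$;*
* *$N_\psi(x,\tau_v,\sigma_v)\ne0$ for every $v$.*

*The residue at $x$ is irreducible.*

Let $\phi_{\psi_v}$ be the $L$-parameter attached to $\psi_v$.

**Corollary E.** *Let $\pi\subset\mathcal A_\psi$ be irreducible, and suppose every $\pi_v$ has $L$-parameter $\phi_{\psi_v}$. Then $\pi$ is cuspidal if and only if, for every summand $(\tau,b)$ with $b\ge2$, there is a summand $(\tau',b-1)$ with $L(\frac12,\tau\times\tau')=0$.*

*If Arthur's character $\varepsilon_\psi$ is trivial, then $\mathcal A_\psi$ contains a non-cuspidal form if and only if some summand with $b\ge 2$ satisfies (G).*

We do not treat even orthogonal, unitary or metaplectic groups. Nor do we translate (L) into a combinatorial condition on the members of a local packet.

## 2. Quoted results

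For a meromorphic family of operators, $\operatorname{ord}_x$ is the least order at $x$ of a matrix coefficient. Identities between local operators hold up to invertible holomorphic scalars. At archimedean places we use smooth Casselman–Wallach representations. Discrete series of general linear groups are taken to be unitary.

**(Q1) Arthur's classification.** We use [A13, Theorems 1.5.1–1.5.3, §2.4, Proposition 7.4.1]. Its remaining prerequisites are supplied in [AGIKMS] and [HD].

A local parameter is *discrete* if it is bounded and is a sum of distinct irreducible self-dual summands of the type of the dual group. Call a local pair $(\pi,\psi)$ an *Arthur pair* if $\pi$ is an irreducible subquotient of
$$\mathrm{Speh}(\delta_1,c_1)\nu^{e_1}\times\dots\times\mathrm{Speh}(\delta_l,c_l)\nu^{e_l}\rtimes\pi_0,\qquad |e_j|<\tfrac12.\tag{2}$$
Here the $\delta_j$ are discrete series, $\pi_0$ lies in the packet of a discrete $\psi_0$, and $\psi$ is the sum of $\psi_0$, the parameters of the Speh factors, and their duals.

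The local components of an irreducible $\pi\subset\mathcal A_\psi$ give Arthur pairs. A tensor product of members of the packets $\Pi_{\psi_v}$ occurs in $\mathcal A_\psi$ if the product of their characters is $\varepsilon_\psi$. The character $\varepsilon_\psi$ is trivial if $\varepsilon(\frac12,\tau_i\times\tau_j)=1$ whenever $\tau_i$ is orthogonal and $\tau_j$ is symplectic.

Each $\Pi_{\psi_v}$ has a member with $L$-parameter $\phi_{\psi_v}$ and trivial character. If $\psi_v$ is unramified, this member is spherical for some hyperspecial subgroup.

**(Q2) $L$-functions** [JS, Sh, MW89]. Let $\tau,\tau'$ be cuspidal. The completed function $L(s,\tau\times\tau')$ has no zeros outside $0<\operatorname{Re}s<1$. It is entire unless $\tau'=\tau^\vee$, in which case its only poles are simple poles at $0$ and $1$. The function $L(s,\tau,R)$ has no zero at integers $s\ge1$, no pole at integers $s\ge2$, and at most a simple pole at $1$. Each $\tau_v$ is a product of representations $\delta\nu^e$, with $\delta$ a discrete series and $|e|<\frac12$.

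**(Q3) Local operators** [A89, MW89]. Standard operators are functorial in the inducing representation and factor into rank-one operators. They converge for tempered data with positive exponent. On general linear groups we normalize the operator on $\sigma\nu^u\times\sigma'$ by dividing by $L(u,\sigma\times\sigma'^\vee)/L(u+1,\sigma\times\sigma'^\vee)$. Opposite normalized operators are mutually inverse. For unitary $\sigma,\sigma'$ they are holomorphic and invertible at $u=0$.

**(Q4) Mœglin's theorem** ([M10], [M11, §5.2]). Over a $p$-adic field, let $\psi$ be bounded, $\pi\in\Pi_\psi$, and $\delta$ a discrete series. Then $N_\psi(s,\delta,\pi)$ is holomorphic at all real $s>0$.

**(Q5) Rohrlich's theorem** ([R]; see [Ka, Theorem 13.5]). Fix a holomorphic newform of even weight and a finite set of primes. Among Dirichlet characters unramified outside that set, all but finitely many give a twist with nonzero central $L$-value.

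## 3. Constant terms

A *support* is a finite multiset $X$ of representations $\rho\nu^y$, with $\rho$ cuspidal on a general linear group. Its degree is $\sum\deg\rho$. Its *slope* is the mean of the numbers $\operatorname{Re}y$, weighted by $\deg\rho$. A *segment* is a support
$$[u,w]_\rho=\{\rho\nu^u,\rho\nu^{u+1},\dots,\rho\nu^w\}.$$

Let $P_m\subset G_n$ be the standard parabolic subgroup with Levi factor $M_m=\mathrm{GL}_m\times G_{n-m}$. For an automorphic form $\varphi$, let $\varphi[X]$ be the component of its normalized constant term along $P_{\deg X}$ with cuspidal support $X$ in the $\mathrm{GL}$ variable. Call a nonempty $X$ *initial* for $\varphi$ if $\varphi[X]\ne0$. We use the same terminology on $\mathrm{GL}_n$.

Langlands' criterion [MW95, I.4.11] says that a form on $G_n$ is square-integrable exactly when all its initial supports have negative slope. A form on $\mathrm{GL}_m$ with support $X$ is square-integrable on $\mathrm{GL}_m(F)\backslash \mathrm{GL}_m(\mathbb A)^1$ exactly when all its proper initial supports have smaller slope than $X$. In that case, by [MW89], $X$ is a segment $[u,w]_\rho$, the form comes from the corresponding Speh representation, and its initial supports are the $[u,u']_\rho$ with $u'\le w$.

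**Lemma 3.1.** *If $X$ is initial for $\varphi$, then $X=\Delta_1+\dots+\Delta_k$, where the $\Delta_j$ are segments of weakly decreasing slope and $\Delta_1$ is initial for $\varphi$. If $k=1$ in every such expression, then $\varphi[X]$ is square-integrable in the $\mathrm{GL}$ variable.*

*In particular, if $\varphi$ is not square-integrable, some segment of slope $\ge0$ is initial for it.*

*Proof.* Regard $\varphi[X]$ as a form on $\mathrm{GL}_{\deg X}$ by fixing the other variables. Among its initial supports of maximal slope, including $X$ itself, choose $\Delta_1$ of minimal degree. The corresponding component is square-integrable in the first variable, so $\Delta_1$ is a segment. Repeat in the remaining $\mathrm{GL}$ variable. The support $\Delta_1+\Delta_2$ is initial, so the slope of $\Delta_2$ is at most that of $\Delta_1$, and so on. For the last assertion, start with an initial $X$ of slope $\ge0$. ∎

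Call $X$ *half-integral* if all its members $\rho\nu^y$ have $\rho$ self-dual and $y\in\frac12\mathbb Z$. For such $X$ define
$$\alpha_X(\rho,y)=\operatorname{mult}_X(\rho\nu^{-y})-\operatorname{mult}_X(\rho\nu^y)\qquad(y>0).$$
This is additive in $X$, and $\alpha_{X^\vee}=-\alpha_X$. It vanishes for a segment of slope zero. For a segment $[u,w]_\rho$ of negative slope, it is the indicator function of the nonempty set
$$\{(\rho,y):y\in u+\mathbb Z,\ \max(w+1,-w)\le y\le -u\}.$$
Write $\mathbf 1_{\tau,x}$ for the indicator function of the point $(\tau,x)$. The only segments with $\alpha=\mathbf 1_{\tau,x}$ are
$$Y_1=[-x,-x]_\tau,\qquad Y_2=[-x,x-1]_\tau.$$
For a summand $(\tau,b)$ of $\psi$ with $b=2x+1\ge2$, put $\Delta_{\tau,b}=Y_1$ in type I and $\Delta_{\tau,b}=Y_2$ in type II. This is the support of $S\nu^{-s_1}$.

The next two statements are close to Mœglin's analysis of constant terms in [M08]. We prove them in the form we need.

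**Lemma 3.2.** *Let $\varphi\in\mathcal A_\psi$.*

(a) *Every initial support $Y$ is half-integral, with $\alpha_Y\ge0$ and $\alpha_Y\neq0$.*

(b) *Suppose $\alpha_Y=\mathbf 1_{\tau,x}$ for some initial $Y$, and put $b=2x+1$. Then $(\tau,b)$ is a summand of $\psi$, and both $Y_1$ and $\Delta_{\tau,b}$ are initial.*

(c) *For each summand with $b\ge2$, we have $\varphi[\Delta_{\tau,b}]\in\mathbb C[\log\nu]\otimes(S\nu^{-s_1}\rtimes\mathcal A_{\psi^-})$.*

(d) *$\varphi$ is cuspidal if and only if all the $\varphi[\Delta_{\tau,b}]$ vanish.*

*Proof.* Put $[\psi]=\sum_i[\frac{1-b_i}2,\frac{b_i-1}2]_{\tau_i}$. The map $\psi\mapsto[\psi]$ is injective on formal integer combinations of pairs.

(a) Extend $Y$ to a full cuspidal support $(Z;\sigma)$ of $\varphi$, where $\sigma$ is cuspidal with parameter $\psi_\sigma$. By [JS], $[\psi]=Z+Z^\vee+[\psi_\sigma]$, so $Y$ is half-integral. Apply Lemma 3.1 to $Y$. The first segment has negative slope, hence so do all the segments.

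(b), (c) Each segment contributes a nonzero amount to $\alpha_Y$, so there is only one. Thus $Y$ is $Y_1$ or $Y_2$, and $\varphi[Y]$ is square-integrable in the $\mathrm{GL}$ variable. In either case $Y_1$ is initial.

Suppose $\varphi[Y]$ is not square-integrable in the other variable. Then $Y+Z$ is initial for some segment $Z$ of slope $\ge0$. Since $\alpha_Z\le0$, part (a) forces $\alpha_{Y+Z}=\mathbf 1_{\tau,x}$. Hence $Y=Y_1$ and $Y+Z=Y_2$. There are therefore two possibilities.

* $Y_2\ne Y_1$ and $Y_2$ is initial. Then $\varphi[Y_2]$ is square-integrable in both variables. Its second variable has a discrete parameter with support $[\psi]-Y_2-Y_2^\vee$, namely $\psi-(\tau,b)-(\tau,b-2)$. So $(\tau,b)$ is a summand of type II.
* Otherwise $\varphi[Y_1]$ is square-integrable in both variables. Then $\psi-(\tau,b)+(\tau,b-2)$ is a discrete parameter, so $(\tau,b)$ is a summand of type I.

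This proves (b) and (c).

(d) A non-cuspidal $\varphi$ has an initial support with one member. By (a) this is $\tau\nu^{-x}$ with $x>0$, and (b) applies. ∎

We now recall the constant terms of Eisenstein series with non-cuspidal data [BL]. Let $S$ be a Speh representation, $V$ a space of square-integrable forms, and $f\in S\rtimes V$, with flat section $f_s$. The constant term of $E(f,s)$ along $P_m$ is a finite sum of meromorphic terms indexed by triples $(I,J,Y)$ of total degree $m$, where:

* $I$ is a left piece and $J$ a disjoint right piece of the segment of $S\nu^s$, and either may be empty;
* $Y$ is empty or initial for a form in $V$.

To obtain a term, take the constant term of $f_s$ that splits off $I$, $J$ and $Y$, apply an intertwining operator, and form an Eisenstein series on $M_m$. Its support in the $\mathrm{GL}_m$ variable is
$$X=I+Y+J^\vee.\tag{3}$$
When $Y$ is empty and $I$ is the whole segment, the term is $f_s$. When $Y$ is empty and $J$ is the whole segment, it is $M(s)f$.

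A *polar coefficient* means a Laurent coefficient of negative degree.

**Proposition 3.3.** *Let $V\subset\mathcal A_\psi$ be a subrepresentation, $\tau$ cuspidal, and $\operatorname{Re}s_0>0$. Assume that $\{\tau^\vee\nu^{-s_0}\}$ is not initial for any form in $V$. Suppose $E(f,s)$ or $M(s)f$ has a pole at $s_0$ for some $f\in\tau\rtimes V$. Then $\tau$ is self-dual, $b=2s_0+1$ is an integer, and $\psi+(\tau,b)-(\tau,b-2)$ is a discrete parameter.*

*Proof.* By hypothesis, $M(s)f$ is the only term with support $\{\tau^\vee\nu^{-s_0}\}$ at $s_0$. So in either case $E(f,s)$ has a nonzero polar coefficient $\Phi$.

Suppose $\Phi$ is not square-integrable. Then a segment $X$ of slope $\ge0$ is initial for it. By (3), $X=Y+\{\tau\nu^{s_0}\}$. Here $Y$ is nonempty, because $f_s$ has no pole. As $X$ is a segment containing $Y$, it is half-integral, and $\alpha_Y-\mathbf 1_{\tau,s_0}=\alpha_X\le0$. Thus $\alpha_Y=\mathbf 1_{\tau,s_0}$. By Lemma 3.2(b), this contradicts the hypothesis.

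So $\Phi$ is square-integrable. Its parameter has support $[\psi]+\{\tau\nu^{s_0},\tau^\vee\nu^{-s_0}\}$, which gives the conclusion. ∎

## 4. Local operators

### Holomorphy

**Proposition 4.1.** *Let $k=\mathbb R$ or $\mathbb C$. Let $\psi$ be a discrete local parameter, $\pi\in\Pi_\psi$, and $\delta$ a discrete series of $\mathrm{GL}_a(k)$. Then $N_\psi(s,\delta,\pi)$ is holomorphic at every real $x>0$.*

*Proof.* We place the operator inside a global operator that has no pole, and arrange that no other factor has a zero.

*Step 1: non-integral points.* Put $\Gamma=\mathbb Z$ for $\mathrm{Sp}_{2n}$ and $\Gamma=\frac12+\mathbb Z$ for $\mathrm{SO}_{2n+1}$. The infinitesimal character of $\pi$ is that of $\phi_\psi$, so its coordinates lie in $\Gamma$. The coordinates of the infinitesimal character of $\delta\nu^x$ are congruent to each other modulo $\mathbb Z$. Suppose they do not lie in $\Gamma$.

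Embed $\pi$ in a principal series $\mu_1\times\dots\times\mu_n\rtimes1$. Then $M(s,\delta,\pi)$ factors into $M(s,\delta,1)$ and general linear operators exchanging some $\mu_j$ with $\delta\nu^s$ or $\delta^\vee\nu^{-s}$. The first converges at $x$. The others are holomorphic at $x$, as one sees by embedding $\delta$ in a principal series: a $\mathrm{GL}_2$ operator can have a pole only if the exponents differ by integers. The function $r(s,\delta,\psi)^{-1}$ is also holomorphic at $x$. This settles the non-integral case.

*Step 2: integral points.* For $m\ge1$, let $D_m$ be the discrete series of $\mathrm{GL}_2(\mathbb R)$ with parameter $\operatorname{Ind}(z/|z|)^m$. Write $\psi=\sum(\delta_i,b_i)$.

* If $k=\mathbb R$, then $\delta_i\in\{1,\mathrm{sgn},D_{m_i}\}$ and $\delta\in\{1,\mathrm{sgn},D_m\}$.
* If $k=\mathbb C$, then $\delta_i=1$ and $\delta=(z/|z|)^m$.

For $1$ and $\mathrm{sgn}$, set the corresponding $m$ or $m_i$ equal to $0$. Both $x+\frac m2$ and $\frac{b_i-1+m_i}2$ lie in $\Gamma$. Hence
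$$2x\in\mathbb Z,\qquad\text{and}\qquad b_i=2x\ \Longrightarrow\ m+m_i\text{ is odd}.\tag{4}$$

*Step 3: globalization.* Let $K=\mathbb Q(i)$, with quadratic character $\omega$. Let $\lambda$ be the unitary Hecke character of $K$ attached to the curve $y^2=t^3-t$, chosen so that $\lambda_\infty(z)=z/|z|$. It is unramified outside $2$ and restricts to $\omega$ on $\mathbb A_{\mathbb Q}^\times$.

For $m\geq1$, let $\theta_m$ be the automorphic induction of $\lambda^m$ to $\mathrm{GL}_2(\mathbb A_{\mathbb Q})$. It is self-dual, with central character $\omega^{m+1}$ and archimedean component $D_m$. It corresponds to a newform of weight $m+1$.

If $k=\mathbb R$, put $F_0=\mathbb Q$ and globalize $1,\mathrm{sgn},D_m$ to $1,\omega,\theta_m$. If $k=\mathbb C$, put $F_0=K$ and globalize $(z/|z|)^m$ to $\lambda^m$. Then base change to $\dot F=F_0(\sqrt{17})$.

This turns $\delta$ into a cuspidal representation $\dot\delta$ and $\psi$ into a parameter $\dot\psi=\sum(\dot\delta_i,b_i)$. The construction preserves orthogonal and symplectic types and the determinant condition, so $\dot\psi$ is discrete.

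The places of $F_0$ above $2$ and $\infty$ split in $\dot F$. Choose members of the local packets of $\dot\psi$ as follows:

* $\pi$ at both archimedean places;
* the same member at both places above $2$;
* a spherical member with trivial character at every other place.

The product of their characters is a square, hence trivial. The local root numbers of a symplectic product $\dot\delta_i\times\dot\delta_j$ are signs. They are equal in pairs above $2$ and $\infty$, and are $1$ elsewhere. So $\varepsilon_{\dot\psi}=1$. By (Q1), our choices define a representation $\dot\pi\subset\mathcal A_{\dot\psi}$.

*Step 4: twisting.* Let $\chi$ be a Dirichlet character whose order and conductor are large powers of $3$. Put $\tau=\dot\delta\otimes(\chi\circ N_{\dot F/\mathbb Q})$. Both archimedean components of $\tau$ equal $\delta$. Its components above $3$ are not self-dual. Proposition 3.3 therefore shows that the global operator on $\tau\nu^s\rtimes\dot\pi$ is holomorphic at $x$. That is,
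$$2\operatorname{ord}_xN_\psi(s,\delta,\pi)+\sum_{w<\infty}\operatorname{ord}_xN_{\dot\psi}(s,\tau_w,\dot\pi_w)+\operatorname{ord}_xr(s,\tau,\dot\psi)\ge0.\tag{5}$$
We show that every term other than the first is $\le0$ when the order of $\chi$ is large.

If $w\nmid6$, the operator takes the spherical vector to the spherical vector, so it does not vanish.

If $w\mid3$, then $\dot\pi_w$ is unramified, and $\tau_w$ is induced from unramified twists of the local component $\chi_w$ of $\chi\circ N$. Both $\chi_w$ and $\chi_w^2$ are ramified. So all the $L$-factors are $1$, and all the rank-one operators are holomorphic and invertible.

If $w\mid2$, the operator equals $N_{\dot\psi}(s+it,\dot\delta_w,\dot\pi_w)$, where $2^{it}=\chi(2)^{\pm1}$. The untwisted operator is a nonzero rational function of $2^{-s}$, so it vanishes at only finitely many values of $2^{-s}$. Since $2$ is a primitive root modulo every power of $3$, the order of $\chi(2)$ is that of $\chi$. These values are therefore avoided.

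Finally, by (Q2) and (4), a zero of $r(s,\tau,\dot\psi)$ at $x$ can only come from a value $L(\frac12,\tau\times\dot\delta_i)$ with $b_i=2x$. Let $\eta$ be the quadratic character of $\mathbb Q(\sqrt{17})$. Such a value is a product of values
$$L(\tfrac12,\theta_l\otimes\chi)\quad\text{and}\quad L(\tfrac12,\theta_l\otimes\chi\eta),\qquad l=|m\pm m_i|.$$
By (4), $l$ is odd, so $\theta_l$ has even weight. By (Q5) these finitely many values are all nonzero when the order of $\chi$ is large.

Now (5) gives $\operatorname{ord}_xN_\psi(s,\delta,\pi)\ge0$. ∎

**Lemma 4.2.** *Let $\delta,\delta'$ be discrete series over any completion of $F$. The normalized operators on $\delta\nu^u\times\mathrm{Speh}(\delta',c)$ and on $\mathrm{Speh}(\delta',c)\times\delta\nu^{-u}$ are holomorphic at all real $u>-\frac12$.*

*Proof* (compare [MW89]). The two cases are dual, so we treat the first. If $u\notin\frac12\mathbb Z$, embed the Speh representation in a product of twists of $\delta'$. Every rank-one induced representation that occurs is irreducible, so its normalized operator is holomorphic and invertible.

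The case $u=0$ is in (Q3). For $u\in\frac12\mathbb Z_{>0}$, use
$$\mathrm{Speh}(\delta',c)\subset\delta'\nu^{-(c-1)/2}\times\mathrm{Speh}(\delta',c-1)\nu^{1/2}.$$
The first of the two resulting operators converges. The second has relative exponent $u-\frac12\ge0$, so we conclude by induction on $c$. ∎

**Corollary 4.3.** *Let $(\pi,\psi)$ be an Arthur pair over $F_v$, and let $\tau$ be cuspidal. Then $N_\psi(s,\tau_v,\pi)$ is holomorphic at all real $s\ge\frac12$.*

*Proof.* Write $\tau_v=\times_l\,\delta'_l\nu^{e'_l}$ and use (2). The normalized operator factors into:

* the operators $N_{\psi_0}(s+e'_l,\delta'_l,\pi_0)$, with $s+e'_l>0$;
* normalized general linear operators with relative exponents $s+e'_l\pm e_j>-\frac12$ or $2s+e'_l+e'_{l'}>0$.

Apply (Q4), Proposition 4.1 and Lemma 4.2. ∎

### The image

The next proof adapts an argument of Kang–Kashiwara–Kim–Oh [KKKO]; see also [LM]. Related $p$-adic irreducibility results are in [M11] and [At]. The order formula (6) is what lets us express cuspidality in terms of $\pi$ alone.

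**Proposition 4.4.** *Let $\tau$ be a local component of a self-dual cuspidal representation of $\mathrm{GL}_a$. Let $x\ge\frac12$, and let $\pi'$ be any irreducible representation of $G_m$ over the same local field. Then $\tau\nu^{-x}\rtimes\pi'$ has a unique irreducible subrepresentation $\pi$. It is the image of the leading Laurent coefficient $M_0$ of $M(s,\tau,\pi')$ at $x$, and*
$$\operatorname{ord}_xM(s,\tau,\pi)=\operatorname{ord}_xM(s,\tau,\pi')+\operatorname{ord}_0L(s,\tau\times\tau).\tag{6}$$

*Proof.* Let $\pi$ be any irreducible subrepresentation. Then $M(s,\tau,\pi)$ is the restriction to $\tau\nu^s\rtimes\pi$ of the composite
$$\begin{aligned}\tau\nu^s\times\tau\nu^{-x}\rtimes\pi'&\xrightarrow{A(s)}\tau\nu^{-x}\times\tau\nu^s\rtimes\pi'\\&\xrightarrow{1\times M(s,\tau,\pi')}\tau\nu^{-x}\times\tau\nu^{-s}\rtimes\pi'\\&\xrightarrow{C(s)}\tau\nu^{-s}\times\tau\nu^{-x}\rtimes\pi'.\end{aligned}$$
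The operator $A(s)$ is holomorphic at $x$, because $2x\ge1$ and the exponents of $\tau$ lie in $(-\frac12,\frac12)$. By (Q3), $C(s)$ has order $\operatorname{ord}_0L(s,\tau\times\tau)$ at $x$. Its leading coefficient is a nonzero scalar, since $\tau\times\tau$ is irreducible. Consequently
$$B=(1\times M_0)\circ A(x)$$
maps $\tau\nu^x\rtimes\pi$ into $\tau\nu^{-x}\rtimes\pi$.

*Claim.* The values $(A(x)f)(1)$, for $f\in\tau\nu^x\rtimes\pi$, span a dense subspace of $\tau\otimes(\tau\nu^x\rtimes\pi')$.

Grant the claim. Evaluating $Bf$ at $1$ shows that $\operatorname{Im}M_0\subset\pi$, so $\operatorname{Im}M_0=\pi$. This also proves uniqueness. The claim further shows that $B$ is nonzero on $\tau\nu^x\rtimes\pi$, which gives (6).

To prove the claim, let $P=P_a\subset G_{m+2a}$. Let $U\subset\mathrm{GL}_{2a}$ be the unipotent radical of type $(a,a)$, and let $w$ exchange the two blocks. Let $e:\pi\to\tau\otimes\pi'$ be evaluation at $1$. It is nonzero, so it has dense image. Up to exchanging the two factors $\tau$,
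$$(A(s)f)(1)(h)=\int_U(1\otimes e)f(wuh)\,du\qquad(h\in G_{m+a}).$$

Let $\bar U'$ be the unipotent radical opposite to $P_a\subset G_{m+a}$. The map $(u,\bar u)\mapsto Pwu\bar u$ identifies $U\times\bar U'$ with an open subset of the locally closed orbit $P\backslash PwP$. So, given $\beta\in C_c^\infty(U)$, $\gamma\in C_c^\infty(\bar U')$ and $\xi\in\tau\otimes\pi$, there is a smooth section $f$ with
$$f(wu\bar u)=\beta(u)\gamma(\bar u)\xi$$
that vanishes on the rest of the closure of the orbit.

For this section the integral is over a compact set, so the formula is valid at $s=x$. Take $\int\beta=1$. The result is the section supported on the big cell with values $\gamma(\bar u)(1\otimes e)\xi$. The space of values in the claim is stable under $G_{m+a}$, so a partition of unity finishes the proof. ∎

Corollary 4.3 and Proposition 4.4 prove **Theorem C**.

If $\psi=\psi'+(\tau,b)-(\tau,b-2)$ with $b=2x+1$, then locally
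$$\frac{r(s,\tau,\psi)}{r(s,\tau,\psi')}=\frac{L(s-x,\tau\times\tau)L(s+x,\tau\times\tau)}{L(s-x+1,\tau\times\tau)L(s+x+1,\tau\times\tau)}.$$
Only $L(s-x,\tau\times\tau)$ has a zero or pole at $x$. For $\pi,\pi'$ as in Proposition 4.4, formula (6) thus becomes
$$\operatorname{ord}_xN_\psi(s,\tau,\pi)=\operatorname{ord}_xN_{\psi'}(s,\tau,\pi').\tag{7}$$

**Lemma 4.5.** *If $\pi_v$ has $L$-parameter $\phi_{\psi_v}$, then $N_\psi(x,\tau_v,\pi_v)\ne0$ for all $x\ge\frac12$.*

*Proof* (following the method of [Z]). Write $\pi_v$ as the Langlands quotient of $\Sigma\rtimes\pi_t$, where $\pi_t$ is tempered and $\Sigma$ is a product of twisted discrete series with positive exponents. The factors of $\tau_v\nu^x$ also have positive exponents. Arrange the factors of $\tau_v\nu^s$ and $\Sigma$ in the order of decreasing exponents at $s=x$. Let $D(s)$ be the resulting induced representation, and $D'(s)$ the one induced from the opposite parabolic. Consider
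$$D(s)\to\tau_v\nu^s\times\Sigma\rtimes\pi_t\to\tau_v\nu^s\rtimes\pi_v\xrightarrow{N_\psi}\tau_v^\vee\nu^{-s}\rtimes\pi_v\to D'(s).$$

The second arrow is the Langlands quotient map. The first and last arrows are products of normalized general linear operators with nonnegative relative exponents, so they are holomorphic at $x$.

Since $\pi_v$ has parameter $\phi_{\psi_v}$, the factor $r(s,\tau_v,\psi_v)$ is the product of the rank-one normalizing factors. The only walls crossed more than once are general linear walls, and opposite crossings cancel by (Q3). So the composite is the normalized long operator on $D(s)$. It is nonzero at $x$ by the Langlands classification. ∎

## 5. Inner products with residues

Fix a summand $(\tau,b)$ of $\psi$ with $b\ge2$. Put $\Delta=\Delta_{\tau,b}$ and $d=\deg\Delta$. For $f\in S\rtimes\mathcal A_{\psi^-}$, write
$$E(f,s)=\sum_kE_k(f)(s-s_1)^k.$$
The segment of $S\nu^{s_1}$ is $[x,x]_\tau$ in type I and $[1-x,x]_\tau$ in type II.

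**Lemma 5.1.** *Consider a term $(I,J,Y)$ in a constant term of $E(f,s)$. Let $X$ be its support at $s_1$.*

(a) *If $\alpha_X\le0$, then either the term is $f_s$, or we are in type II and the triple is $([1-x,x-1]_\tau,\emptyset,\emptyset)$. In the second case $\alpha_X=0$.*

(b) *If $X=\Delta$, then either the term is $M(s)f$, or we are in type II and the triple is $([1-x,x-1]_\tau,[x,x]_\tau,\emptyset)$.*

*Proof.* Since $(\tau,b)$ is not a summand of $\psi^-$, Lemma 3.2(b) gives $\alpha_Y\ne\mathbf 1_{\tau,x}$.

Suppose $I$ is the whole segment. Then $X$ contains $\tau\nu^x$, so $X\ne\Delta$. Also $\alpha_X=\alpha_Y-\mathbf 1_{\tau,x}$, which is $\le0$ only if $Y$ is empty.

Otherwise each of $I$, $J^\vee$ and $Y$ has $\alpha\ge0$. Each of these is nonzero unless the support is empty or is $I=[1-x,x-1]_\tau$. This proves (a).

If $X=\Delta$, then $\alpha_Y\le\mathbf 1_{\tau,x}$, so $Y$ is empty. By degree, $I$ and $J$ exhaust the segment. If $I$ is nonempty and $J$ has at least two members, then $\tau\nu^{1-x}$ occurs twice in $X$, which is impossible. This proves (b). ∎

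**Lemma 5.2.** *$E_k(f)\in\mathcal A_\psi$ for $k<0$.*

*Proof.* By Lemma 3.1, square-integrability follows if both terms in Lemma 5.1(a) are holomorphic at $s_1$. This is clear for $f_s$. The other term is a twist of $S'$ tensored with an Eisenstein series attached to $\tau\nu^{x+s-s_1}\otimes\mathcal A_{\psi^-}$. Neither $(\tau,b)$ nor $(\tau,b-2)$ is a summand of $\psi^-$. So this series is holomorphic at $s_1$, by Lemma 3.2(b) and Proposition 3.3. The unramified Hecke eigenvalues identify the parameter of $E_k(f)$ as $\psi$. ∎

Let $\Lambda^T$ be Arthur's truncation operator [A80]. For automorphic forms on $G_n$, put
$$\mathcal J^T(\varphi_1,\varphi_2)=\int_{G_n(F)\backslash G_n(\mathbb A)}\Lambda^T\varphi_1\cdot\overline{\varphi_2}.$$
We use the following standard properties [A80, JLR, La].

For sufficiently regular $T$, this is an exponential polynomial in $T$. Its exponents are among the sums $\mu_1+\bar\mu_2$ of exponents of the two forms along a common parabolic subgroup. Its *polynomial part* is the term with exponent zero. If both forms are square-integrable, the polynomial part is their inner product, as one sees by letting $T\to\infty$.

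Let $T_m$ be the sum of the first $m$ coordinates of $T$. Let $a_m(t)\in\mathbb R_{>0}$ be the central element of $\mathrm{GL}_m(\mathbb A)$ with $\log\nu=t$. Differentiating the characteristic functions in the definition of $\Lambda^T$ gives
$$\frac{\partial \mathcal J^T}{\partial T_m}=c_m\int_{\mathbf K}\int_{M_m(F)\backslash M_m(\mathbb A)^1}\bigl(\Lambda^{T,M_m}\varphi_{1,P_m}\cdot\overline{\varphi_{2,P_m}}\bigr)(a_m(T_m)hk)\,dh\,dk.\tag{8}$$
Here $c_m>0$, the constant terms are normalized, and $\mathbf K$ is the maximal compact subgroup.

**Lemma 5.3.** *Take two automorphic forms on $G_n$ or on $M_m$, each with a single cuspidal support. The polynomial part of their truncated inner product vanishes unless the supports are Hermitian dual. On $M_m$ we include the dependence on $T_m$, as in (8).*

*Proof.* By Franke's theorem ([F], [FS, Theorem 1.4]), each form is a sum of derivatives of regularized cuspidal Eisenstein series, taken at points $(\sigma_j,\lambda_j)$ in its cuspidal support.

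Langlands' formula [A80, §4] expresses the truncated inner product of two cuspidal Eisenstein series as a sum of exponentials $e^{(w_1\lambda_1+w_2\bar\lambda_2)(T)}$. The coefficients are meromorphic and independent of $T$, and they vanish unless $w_1\sigma_1=w_2\sigma_2$. Taking iterated Laurent coefficients only multiplies these exponentials by polynomials in $T$. So the exponent zero requires both $w_1\sigma_1=w_2\sigma_2$ and $w_1\lambda_1=-w_2\bar\lambda_2$. ∎

**Proposition 5.4.** *A form $\varphi\in\mathcal A_\psi$ is orthogonal to all $E_k(f)$ with $k<0$ if and only if $\varphi[\Delta]=0$.*

*Proof.* Put
$$q(t)=c_d\int_{\mathbf K}\int_{M_d(F)\backslash M_d(\mathbb A)^1}\bigl(f_{s_1}\overline{\varphi[\Delta]}\bigr)(a_d(t)hk)\,dh\,dk.$$
By Lemma 3.2(c), this converges and is a polynomial in $t$. It vanishes for all $f$ exactly when $\varphi[\Delta]=0$.

For generic $s$, write
$$\mathcal J^T(E(f,s),\varphi)=\sum_jp_j(s,T)e^{\mu_j(s)(T)}.$$
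The $\mu_j$ are finitely many distinct affine functions of $s$, and the $p_j$ are polynomials in $T$ of bounded degree. Their coefficients are meromorphic in $s$, since one can solve for them from finitely many values of $T$.

Let $\mathcal J_0^T(s)$ be the sum of the terms with $\mu_j(s_1)=0$. Its $k$-th Laurent coefficient at $s_1$ is the polynomial part of $\mathcal J^T(E_k(f),\varphi)$.

Apply (8) to $E_k(f)$ and $\varphi$, and take polynomial parts. By Lemma 5.3, a component $E_k(f)[X]$ contributes only if $X^\vee$ is initial for $\varphi$. In that case $\alpha_X\le0$ and $\alpha_X\ne0$. By Lemma 5.1(a), only the term $f_s$ contributes, and it pairs with $\varphi[\Delta]$. Both are square-integrable on the Levi subgroup. Therefore
$$\frac{\partial \mathcal J_0^T(s)}{\partial T_m}=0\quad(m\ne d),\qquad\frac{\partial \mathcal J_0^T(s)}{\partial T_d}=e^{(s-s_1)T_d}q(T_d).$$

For generic $s$, the cuspidal supports of $E(f,s)$ and $\varphi$ are not Hermitian dual. So $\mathcal J_0^T(s)$ has no polynomial part, by Lemma 5.3. This fixes the constant of integration:
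$$\mathcal J_0^T(s)=\int_{-\infty}^{T_d}e^{(s-s_1)t}q(t)\,dt\qquad(\operatorname{Re}s>s_1).$$
Comparing polar parts and using Lemma 5.2, we obtain
$$\langle E_{-j-1}(f),\varphi\rangle=(-1)^jq^{(j)}(0)\qquad(j\ge0).$$
The proposition follows. ∎

## 6. Proofs of the global theorems

### Proof of Theorem B

For the moment, let $\mathcal R_{\tau,b}$ be the span of all polar coefficients $E_k(f)$. By Lemma 5.2 it is a subrepresentation of the admissible unitary representation $\mathcal A_\psi$. Proposition 5.4 says that
$$\mathcal R_{\tau,b}^\perp=\{\varphi\in\mathcal A_\psi:\varphi[\Delta]=0\}.\tag{9}$$
Together with Lemma 3.2(d), this proves part 2. It also shows that $\varphi\mapsto\varphi[\Delta]$ is injective on $\mathcal R_{\tau,b}$. We can therefore study the pole through the terms in Lemma 5.1(b).

*Type I.* The only term is
$$M(s)f=r(s,\tau,\psi')\bigotimes_vN_{\psi'}(s,\tau_v,\cdot)\,f.$$
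The local operators are holomorphic at $x$ by Corollary 4.3. Exactly one factor of $r(s,\tau,\psi')$ has a pole at $x$, and this pole is simple. It comes from the summand $(\tau,b-2)$ if $b>2$, and from $L(2s,\tau,R)$ if $b=2$. By (Q2), the only factors that can vanish are the central values in (G).

Thus the pole is at most simple. It is absent if (G) fails, and (1) holds if (G) holds.

*Type II.* Put $s=\frac12+\epsilon$. The constant term of the Speh representation gives an embedding
$$\iota:S\nu^s\hookrightarrow S'\nu^\epsilon\times\tau\nu^{x+\epsilon}.$$
Consider the global operators
$$\begin{aligned}S'\nu^\epsilon\times\tau\nu^{x+\epsilon}\rtimes\mathcal A_{\psi^-}&\xrightarrow{M_\tau}S'\nu^\epsilon\times\tau\nu^{-x-\epsilon}\rtimes\mathcal A_{\psi^-}\\&\xrightarrow{M_{\mathrm{GL}}}\tau\nu^{-x-\epsilon}\times S'\nu^\epsilon\rtimes\mathcal A_{\psi^-}.\end{aligned}$$
The two terms in Lemma 5.1(b) are $M(s)f$ and the Eisenstein series on $\mathrm{GL}_d$ formed from $M_\tau\iota f$.

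Take their further constant terms along the parabolic subgroup of type $(a,d-a)$, and keep the part whose first support at $\epsilon=0$ is $\{\tau\nu^{-x}\}$. By Lemma 3.2(c), this operation is injective on the forms $E_k(f)[\Delta]$ with $k<0$.

The first term gives $M_{S'}(\epsilon)M_{\mathrm{GL}}M_\tau\iota f$, by factorization of intertwining operators. The second gives $M_{\mathrm{GL}}M_\tau\iota f$, since its other contribution begins with $\tau\nu^{1-x}$. Their sum is
$$\kappa(\epsilon)\,(1+M_{S'}(\epsilon))\,N_{\mathrm{GL}}N_\tau\,\iota f.\tag{10}$$
Here $N_{\mathrm{GL}}$ and $N_\tau$ are the tensor products of the local normalized operators, and
$$\kappa(\epsilon)=r(x+\epsilon,\tau,\psi^-)\frac{L(1+2\epsilon,\tau\times\tau)}{L(2x+2\epsilon,\tau\times\tau)}.$$

All the operators in (10) are holomorphic at $0$, by Lemma 4.2, Corollary 4.3 and the unitarity of $M_{S'}$ on the imaginary axis. We have $x\ge1$, and $\psi^-$ contains neither $(\tau,b)$ nor $(\tau,b-2)$. So by (Q2), $\kappa$ has a simple pole at $0$ if (G) holds and is holomorphic otherwise. Again the pole of $E(f,s)$ is at most simple, and it is absent if (G) fails.

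Assume (G). The normalized operator
$$N':\tau\nu^x\times S'\to S'\times\tau\nu^x$$
has image $\iota(S\nu^{1/2})$. Indeed, at each place the long operator on $\tau_v\nu^x\times\dots\times\tau_v\nu^{1-x}$ factors as a surjection onto $\tau_v\nu^x\times S'_v$ followed by $N'_v$. Its image is $S_v\nu^{1/2}$, the unique irreducible subrepresentation of its target.

Moreover, $N_{\mathrm{GL}}N_\tau N'$ is the operator $N_{\psi'}(x,\tau,\cdot)$ attached to the representation $S'\rtimes\mathcal A_{\psi^-}$. So at $\epsilon=0$, the map $N_{\mathrm{GL}}N_\tau\iota$ has the same image as this operator.

By functoriality, $N_{\psi'}(x,\tau,\cdot)$ commutes with $1+M_{S'}(0)$, which is twice the projection onto $\mathcal V$. The residues of (10) therefore form the image of $N_{\psi'}(x,\tau,\cdot)$ on $\tau\nu^x\rtimes\mathcal V$. The constituents of $\mathcal V$ give Arthur pairs at every place, so Corollary 4.3 applies to them. This proves (1) in type II, and completes part 1.

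*Identification by (L).* Assume (G). Let $\pi\subset\mathcal R_{\tau,b}$ be irreducible. By (1) and Proposition 4.4, there is a $\pi'$ with
$$\pi_v\cong\operatorname{Im}N_{\psi'}(x,\tau_v,\pi'_v)\ne0\quad\text{for all }v.$$
By (7), $\pi$ satisfies (L).

Conversely, let $\pi\subset\mathcal A_\psi$ be irreducible and satisfy (L). In $r(s,\tau,\psi)$, the summand $(\tau,b)$ contributes $L(s-x,\tau\times\tau)$, which has a pole at $x$. By (G) and (Q2), no factor cancels it. Hence the global operator on $\tau\nu^s\rtimes\pi$ has a pole at $x$.

But $\psi+(\tau,b)-(\tau,b-2)$ contains $(\tau,b)$ twice, so it is not discrete. By Proposition 3.3, $\{\tau\nu^{-x}\}$ must be initial for some $\varphi\in\pi$. Lemma 3.2(b) gives $\varphi[\Delta]\ne0$.

By (9), the complement $\mathcal R_{\tau,b}^\perp$ thus has no irreducible subrepresentation satisfying (L). Since (L) depends only on the isomorphism class, every irreducible subrepresentation satisfying (L) lies in $\mathcal R_{\tau,b}$. ∎

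### Proof of Theorem A

By Theorem B, the orthogonal complement of the cusp forms in $\mathcal A_\psi$ is the sum of the full isotypic components of those $\pi$ for which some summand satisfies (G) and (L). The remaining isotypic components are therefore cuspidal. ∎

### Proofs of the corollaries

A cuspidal $\sigma$ has no initial supports. By Proposition 3.3, a pole can therefore occur only where $\psi^+=\psi+(\tau,b)-(\tau,b-2)$ is discrete. In that case $(\tau,b)$ is a summand of $\psi^+$ of type I. The type I computation above, applied to $\psi^+$ and restricted to $f\in\tau\rtimes\sigma$, gives the remaining two conditions. The residue is $\bigotimes_v\operatorname{Im}N_\psi(x,\tau_v,\sigma_v)$, which is irreducible by Theorem C. This proves Corollary D.

Under the hypothesis of Corollary E, condition (L) always holds by Lemma 4.5, so the first assertion follows from Theorem A. If $\varepsilon_\psi=1$, then (Q1) provides a $\pi\subset\mathcal A_\psi$ satisfying that hypothesis, and the second assertion follows. ∎

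## References

[A80] J. Arthur, *A trace formula for reductive groups II*, Compositio Math. 40 (1980).

[A89] J. Arthur, *Intertwining operators and residues I*, J. Funct. Anal. 84 (1989).

[A13] J. Arthur, *The endoscopic classification of representations*, AMS Colloq. Publ. 61 (2013).

[AGIKMS] H. Atobe, W. T. Gan, A. Ichino, T. Kaletha, A. Mínguez, S. W. Shin, *Local intertwining relations and co-tempered A-packets of classical groups*, arXiv:2410.13504.

[At] H. Atobe, *On the socles of certain parabolically induced representations of p-adic classical groups*, arXiv:2109.12819.

[BL] J. Bernstein, E. Lapid, *On the meromorphic continuation of Eisenstein series*, J. Amer. Math. Soc. 37 (2024).

[F] J. Franke, *Harmonic analysis in weighted $L_2$-spaces*, Ann. Sci. ÉNS 31 (1998).

[FS] J. Franke, J. Schwermer, *A decomposition of spaces of automorphic forms, and the Eisenstein cohomology of arithmetic groups*, Math. Ann. 311 (1998).

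[GJS] D. Ginzburg, D. Jiang, D. Soudry, *Poles of L-functions and theta liftings for orthogonal groups*, J. Inst. Math. Jussieu 8 (2009).

[H] D. Hegde, *A simple construction of the automorphic residual spectrum*, arXiv:2608.19129.

[HD] C. Halleck-Dubé, *The weighted fundamental lemma for non-split groups*, arXiv:2611.26750.

[JL] D. Jiang, B. Liu, *On cuspidality of global Arthur packets for symplectic groups*, arXiv:1601.01665.

[JLR] H. Jacquet, E. Lapid, J. Rogawski, *Periods of automorphic forms*, J. Amer. Math. Soc. 12 (1999).

[JLZ] D. Jiang, B. Liu, L. Zhang, *Poles of certain residual Eisenstein series of classical groups*, Pacific J. Math. 264 (2013).

[JS] H. Jacquet, J. Shalika, *On Euler products and the classification of automorphic representations I, II*, Amer. J. Math. 103 (1981).

[JW] D. Jiang, C. Wu, *Periods and $(\chi,b)$-factors of cuspidal automorphic forms of symplectic groups*, Israel J. Math. 225 (2018).

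[Ka] K. Kato, *p-adic Hodge theory and values of zeta functions of modular forms*, Astérisque 295 (2004).

[KKKO] S.-J. Kang, M. Kashiwara, M. Kim, S.-j. Oh, *Simplicity of heads and socles of tensor products*, Compos. Math. 151 (2015).

[KO] D. Kazhdan, A. Okounkov, *On the unramified Eisenstein spectrum*, preprint (2022).

[La] E. Lapid, *On Arthur's asymptotic inner product formula of truncated Eisenstein series*, Clay Math. Proc. 13 (2011).

[LM] E. Lapid, A. Mínguez, *Geometric conditions for □-irreducibility of certain representations of the general linear group over a non-archimedean local field*, Adv. Math. 339 (2018).

[M91] C. Mœglin, *Orbites unipotentes et spectre discret non ramifié*, Compositio Math. 77 (1991).

[M01] C. Mœglin, *Conjectures sur le spectre résiduel*, J. Math. Soc. Japan 53 (2001).

[M08] C. Mœglin, *Formes automorphes de carré intégrable non cuspidales*, Manuscripta Math. 127 (2008).

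[M10] C. Mœglin, *Holomorphie des opérateurs d'entrelacement normalisés à l'aide des paramètres d'Arthur*, Canad. J. Math. 62 (2010); arXiv:0801.3339.

[M11] C. Mœglin, *Image des opérateurs d'entrelacements normalisés et pôles des séries d'Eisenstein*, Adv. Math. 228 (2011); arXiv:0906.4421.

[MW89] C. Mœglin, J.-L. Waldspurger, *Le spectre résiduel de GL(n)*, Ann. Sci. ÉNS 22 (1989).

[MW95] C. Mœglin, J.-L. Waldspurger, *Spectral decomposition and Eisenstein series*, Cambridge Univ. Press (1995).

[R] D. Rohrlich, *L-functions and division towers*, Math. Ann. 281 (1988).

[Sh] F. Shahidi, *On certain L-functions*, Amer. J. Math. 103 (1981).

[W] C. Wu, *Periods and $(\chi,b)$-factors of cuspidal automorphic forms of metaplectic groups*, arXiv preprint (2020).

[Z] Y. Zhang, *The holomorphy and nonvanishing of normalized local intertwining operators*, Pacific J. Math. 180 (1997).
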